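\documentclass[11pt,leqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\dist}{\operatorname{dist}}

\title{Large modulations of periodic reaction diffusion waves:
Global validity of the Whitham equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By applying the semigroup decomposition of Johnson, Noble, Rodrigues and
Zumbrun locally in space and time, we justify modulation theory for
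diffusively spectrally stable periodic waves of reaction diffusion systems,
for all time and in every dimension. The wave vector may vary by order one
and need not converge at infinity. Any slowly varying solution of the
second-order Whitham equation that obeys a no-shock bound is followed,
uniformly in space and time, by every solution starting uniformly close to
the associated modulated wave. It follows that each compact convex set of
stable wave vectors of a symmetric stationary pattern is nonlinearly stable as
a whole, that stripes are orbitally stable in the uniformly local sense
whatever their orientation field, and that rarefaction waves of arbitrary
strength between traveling wave trains are stable. The key step is an
iteration that uses no fixed background wave and passes all long-time
estimates to a scalar equation with a maximum principle.
\end{abstract}
\maketitle

\section{Introduction}

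Periodic waves of reaction diffusion systems come in families indexed by the
wave vector. The stable members fill an open set, the \emph{Busse balloon}.
Modulation theory \cite{HK,CN,DSSS} predicts how a pattern evolves when its
local wave vector wanders slowly through this set.

The rigorous long-time theory has been built around one wave at a time.
Schneider \cite{S} proved diffusive stability under localized perturbations.
Johnson, Noble, Rodrigues and Zumbrun \cite{JNRZ1,JNRZ2} and Sandstede,
Scheel, Schneider and Uecker \cite{SSSU} allowed a small phase shift between
the two ends of the line, and Iyer and Sandstede \cite{IS} a large one.
De Rijk \cite{dR} removed all localization, and Alexopoulos and de Rijk
\cite{AdR} treated large bounded phases. For two-dimensional results see
\cite{dRS,MR}. In these works the wave vector is a small perturbation of a
constant, to which it returns. Stability in the presence of different wave
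numbers at $\pm\infty$ is stated as an open problem in \cite{AdR}.

Wider classes of modulations are justified in \cite{DSSS} on bounded intervals
of slow time, and weak shock profiles are constructed and shown to be stable
there. The closest global result with an order-one range of wave numbers is
that of Gallay and Mielke \cite{GM}, following \cite{BK,CE}. It describes the
mixing of two stable rolls of the one-dimensional real Ginzburg--Landau
equation, and relies on the gauge symmetry of that equation.

Here we show, for general systems in any dimension, that
\emph{a slowly varying, shock-free solution of the Whitham equation describes
the true dynamics for all time, however far its wave vector ranges within the
balloon.}

\medskip
Consider
\begin{equation}\label{rd}
u_t=D\Delta u+f(u),\qquad x\in\R^d,\quad u\in\R^n,
\end{equation}
with $D+D^{\mathsf T}$ positive definite. Write $\T=\R/2\pi\Z$. We assume:
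\begin{enumerate}
\item[(H1)] $f\in C^\infty(\R^n;\R^n)$.
\item[(H2)] For $k\in\cB:=\{k\in\R^d:|k|\in J\}$, where $J\subset(0,\infty)$
is an open interval, \eqref{rd} has solutions $U(k\cdot x+\omega(k)t;k)$.
The profile $U(\theta;k)$ is nonconstant and $2\pi$-periodic in $\theta$, and
$U$ and $\omega$ are smooth and depend on $k$ only through $|k|$.
\end{enumerate}
The Bloch operators of these waves, acting on $L^2(\T)$, are
\[
L_{k,\xi}=D(k\partial_\theta+i\xi)^2-\omega(k)\partial_\theta+f'(U),
\qquad \xi\in\R^d .
\]
We impose diffusive spectral stability for each $k\in\cB$:
\begin{enumerate}
\item[(D1)] Zero is an algebraically simple eigenvalue of $L_{k,0}$, and the
remaining spectrum lies in $\Re\lambda<0$.
\item[(D2)] $\Re\sigma(L_{k,\xi})\le-\vartheta|\xi|^2$ for
$|\xi\cdot k|\le|k|^2/2$, with $\vartheta>0$ locally uniform in $k$.
\end{enumerate}
When $D=\mathrm{Id}$, these conditions follow from their one-dimensional
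versions. We write $\omega'$ and $\omega''$ for the gradient and Hessian in $k$.
The critical eigenvalue has the expansion
\begin{equation}\label{lambda}
\lambda(\xi)=i\omega'(k)\cdot\xi-A(k)\xi\cdot\xi+O(|\xi|^3),
\end{equation}
with $A(k)$ real, symmetric and positive definite. The second-order Whitham
equation for the phase is
\begin{equation}\label{whit}
\Psi_t=\omega(\nabla\Psi)+A(\nabla\Psi):\nabla^2\Psi .
\end{equation}

Turing stripes usually have a further property:
\begin{enumerate}
\item[(S)] $\omega\equiv0$ and $U(-\theta;k)=\mathsf RU(\theta;k)$, where
$\mathsf R$ is a constant matrix with $\mathsf R^2=\mathrm{Id}$,
$\mathsf RD=D\mathsf R$ and $f(\mathsf Ru)=\mathsf Rf(u)$.
\end{enumerate}
For even stationary patterns, $\mathsf R=\mathrm{Id}$. Under (S), equation
\eqref{whit} is the phase diffusion equation of Cross and Newell \cite{CN}.

Throughout, $\|\cdot\|$ is the norm of $L^\infty(\R^d)$, initial data $u_0$
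are bounded and uniformly continuous, and
\[
\ell(t)=(t+\eps^{-2})^{1/2}.
\]

\begin{theorem}\label{main}
Assume (H1)--(H2) and (D1)--(D2). Let $\cK\subset\cB$ be compact and $M\ge1$.
Put $\nu=2$, or $\nu=1$ if (S) holds. There are $\delta_0,C>0$ with the
following property. Let $\Psi$ be a solution of \eqref{whit}, smooth for
$t>0$, with $\Psi$ and $\nabla\Psi$ continuous up to $t=0$, such that for some
$\eps>0$
\begin{equation}\label{W}
\nabla\Psi(x,t)\in\cK,\qquad \|\nabla^2\Psi(t)\|\le M\ell(t)^{-\nu}
\qquad(x\in\R^d,\ t>0).
\end{equation}
Suppose that
\[
E_0:=\big\|u_0-U(\Psi;\nabla\Psi)|_{t=0}\big\|+\eps^{1/2}\le\delta_0 .
\]
Then the solution of \eqref{rd} with data $u_0$ is global, and
\begin{equation}\label{uniform}
\sup_{t\ge0}\|u(t)-U(\Psi(t);\nabla\Psi(t))\|\le CE_0 .
\end{equation}
Moreover, there is a phase $\psi(\cdot,t)$ such that, for all $t\ge0$,
\begin{equation}\label{decay}
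\begin{aligned}
\|\psi-\Psi\|+(1+t)^{1/2}\|\nabla\psi-\nabla\Psi\|&\le CE_0,\\
\|u-U(\psi;\nabla\psi)\|&\le CE_0(1+t)^{-1}+C\ell(t)^{-\nu}.
\end{aligned}
\end{equation}
\end{theorem}

Neither $\cK$ nor $M$ has to be small, and nothing is localized. The rate in
\eqref{W} is that of a rarefaction wave when $\nu=2$, and that of parabolic
scaling when $\nu=1$. Note that \eqref{uniform} compares $u$ with a function
computed from \eqref{whit} alone, with no adjustment of the phase.

The next three theorems verify \eqref{W} for natural classes of data. All of
them assume (H1)--(H2) and (D1)--(D2).

\begin{theorem}[Stability of the balloon]\label{balloon}
Assume (S), and let $\cK\subset\cB$ be compact and convex. Let
$\Psi_0\in C^2(\R^d)$ satisfy $\nabla\Psi_0\in\cK$ and
$\|\nabla^2\Psi_0\|\le\eps$. Then \eqref{whit} has a global solution with data
$\Psi_0$ that satisfies \eqref{W} with $\nu=1$ and $M$ depending only on $\cK$
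and the system. Hence \eqref{uniform}--\eqref{decay} hold when $E_0$ is small.

If in addition $\lambda^{-1}\Psi_0(\lambda x)$ converges locally uniformly as
$\lambda\to\infty$, then $\nabla\psi(\sqrt t\,y,t)$ converges, locally
uniformly in $y$, to the gradient at time one of the self-similar solution of
\eqref{whit} issued from that limit.
\end{theorem}

For $d=1$, the set $\cK$ can be any compact subinterval of the stable band.
In particular, any two Turing patterns of that band mix diffusively.

For $d\ge2$, a pattern may look like a fixed stripe near every point while its
orientation turns through arbitrary angles. Given $k_*\in J$, define
\[
\dist_*(u)=\sup_{x_0\in\R^d}\ \inf_{|k|=k_*,\ \theta\in\T}\
\sup_{|x-x_0|\le1}|u(x)-U(k\cdot x+\theta;k)| .
\]

\begin{theorem}[Uniformly local orbital stability]\label{orbital}
Assume (S). For every $\rho>0$ there is $\delta>0$ such that, if
$\dist_*(u_0)\le\delta$, then $u$ is global and $\dist_*(u(t))\le\rho$ for all
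$t\ge0$.
\end{theorem}

For example, let $d=2$, $e(\alpha)=(\cos\alpha,\sin\alpha)$ and
$\Psi_0=k_*\,x\cdot e(\gamma\log(1+|x|^2))$. For small $\gamma\ne0$ the
theorem applies to $u_0=U(\Psi_0;\nabla\Psi_0)$, whose wave vector winds
infinitely often around the origin.

\begin{theorem}[Rarefaction waves of any strength]\label{rare}
Let $\cK\subset\cB$ be compact and convex, with $\pm\omega''$ negative definite
on $\cK$. Let $\Psi_0$ be smooth, with bounded derivatives of all positive
orders, and suppose that $\nabla\Psi_0\in\cK$ and
$0\le\pm\nabla^2\Psi_0\le\eps^2\,\mathrm{Id}$. For small $\eps$, the solution
of \eqref{whit} with data $\Psi_0$ satisfies \eqref{W} with $\nu=2$ and $M$
depending only on $\cK$ and the system. Hence \eqref{uniform}--\eqref{decay}
hold when $E_0$ is small. Furthermore, the classical solution $\Psi^0$ of
$\Psi^0_t=\omega(\nabla\Psi^0)$ with the same data is global, and
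\begin{equation}\label{inviscid}
\|\nabla\psi-\nabla\Psi^0\|\le CE_0(1+t)^{-1/2}
+C\ell(t)^{-1}\log^{1/2}(1+\eps^2t).
\end{equation}
\end{theorem}

For $d=1$ the initial wave number has limits $k_\pm$, and \eqref{inviscid}
shows that $\psi_x$ converges uniformly to the centered rarefaction wave
joining them. Any $k_\pm\in J$ are allowed, provided that $\omega''\ne0$
between them and the group velocity $-\omega'$ increases from $k_-$ to $k_+$.

\begin{remark}
Examples satisfying (S) include the rolls of the real Ginzburg--Landau
equation, with $J=(0,1/\sqrt3)$ and $\mathsf R$ complex conjugation, and the
one-dimensional Brusselator patterns of \cite{SZJV}. For plane waves of the
complex Ginzburg--Landau equation, $\omega''$ is a constant multiple of the
identity.
\end{remark}

\begin{remark}
We do not treat modulations that produce shocks, which \eqref{W} excludes. A
strong shock has width of order one, so \eqref{whit} cannot be expected to
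determine its fate. Nor do we claim that a wide annulus of wave vectors is
invariant under \eqref{whit}. Theorem \ref{balloon} uses convexity, and
Theorem \ref{orbital} uses a rigidity property of thin annuli.
\end{remark}

The main obstacle is that $u$ is not close to any single wave, even after a
change of coordinates, so the semigroup of one linearized operator cannot be
used globally. We use the splitting of \cite{JNRZ1}, into a phase part and a
faster decaying part, only for a large fixed time $T$ and with the wave vector
frozen at each point. At the end of each time step the phase part of the error
is added to the phase. What remains has contracted by a factor $T^{-1/2}$.
Between these updates the phase correction solves a scalar parabolic equation.
Its maximum principle controls both the large variable coefficients and the
critical quadratic term. The updates are summable, because the residual is
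integrable in time. For $\nu=1$ this last fact depends on a cancellation
supplied by (S).

The correctors we use are those of the formal theory \cite{CN,DSSS}.
Isolating a viscous Hamilton--Jacobi equation in order to handle bounded data
follows \cite{dR,AdR}; see also \cite{dRvW} for planar fronts. Rescaling at
discrete times is familiar from \cite{BK,S}.

\section{Preliminaries}\label{s:prelim}

Fix a compact neighborhood $\cK'$ of $\cK$ in $\cB$. Constants $C$ depend only
on the system, on $\cK'$ and $M$, and on the number of derivatives involved.
Constants that may also depend on the step $T$ are written $C_T$. We take
$\eps\le1$.

Write $L_k=L_{k,0}$. Let $\tilde U$ span the kernel of its adjoint, with
$\langle\tilde U,U_\theta\rangle=1$. Differentiating the profile equation
$\omega U_\theta=|k|^2DU_{\theta\theta}+f(U)$ gives
\[
L_kU_\theta=0,\qquad
L_kU_{k_j}=\omega_{k_j}U_\theta-2k_jDU_{\theta\theta}.
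\]
Let $F_{ij}$ be the part of
$\omega_{k_i}U_{k_j}-D(\delta_{ij}U_\theta+2k_iU_{\theta k_j})$ that is
symmetric in $i,j$. By (D1) we may define smooth functions $A_{ij}(k)$ and
$V_{ij}(\theta;k)$ by
\begin{equation}\label{cell}
A_{ij}=-\langle\tilde U,F_{ij}\rangle,\qquad
L_kV_{ij}=F_{ij}+A_{ij}U_\theta,\qquad \langle\tilde U,V_{ij}\rangle=0 .
\end{equation}
Since $L_{k,\xi}=L_k+2i(\xi\cdot k)D\partial_\theta-|\xi|^2D$, the function
$U_\theta+i\xi\cdot U_k-\sum V_{ij}\xi_i\xi_j$ is an eigenfunction up to
$O(|\xi|^3)$, with eigenvalue \eqref{lambda}. Thus $A$ is the matrix in
\eqref{whit}, and $A\ge\vartheta$ by (D2).

Under (S), call $\varphi$ even or odd according as
$\mathsf R\varphi(-\theta)=\pm\varphi(\theta)$. Then $L_k$ preserves parity.
Its kernel is spanned by the odd function $U_\theta$, so it is invertible on
even functions. The $F_{ij}$ are odd, hence so are the $V_{ij}$.

Given a phase $\psi$ with $k=\nabla\psi$ and a function $\cU(\theta,x,t)$, set
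$u_a=\cU(\psi(x,t),x,t)$. The residual
$\cR=\partial_tu_a-D\Delta u_a-f(u_a)$ is the value at $\theta=\psi$ of
\begin{equation}\label{chain}
\psi_t\,\cU_\theta+\cU_t
-D\big(|k|^2\cU_{\theta\theta}+2k\cdot\nabla\cU_\theta
+\Delta\psi\,\cU_\theta+\Delta\cU\big)-f(\cU).
\end{equation}

\begin{lemma}\label{reg}
If \eqref{W} holds for $0<t\le t_1$, then on that interval
\[
\|\nabla^j\Psi(t)\|\le C_j\,\ell(t)^{-\nu}\,t^{1-j/2},\qquad j\ge2,
\]
with $C_j$ independent of $t_1$ and $\eps$.
\end{lemma}

\begin{proof}
Fix $(x_0,t_0)$ and put $r=\sqrt{t_0}$, $m=M\ell(t_0/2)^{-\nu}$ and
$k=\nabla\Psi$. On $[t_0/2,t_0]$ we have $|\nabla k|\le m$ and $mr\le C$.
Moreover, either $mr^2\le C$ or $\omega\equiv0$. Each component of $k$ solves
\[
k_t=A(k):\nabla^2k+b\cdot\nabla k,\qquad b=\omega'(k)+A'(k):\nabla^2\Psi .
\]
Let $\dot x(t)=-\omega'(k(x(t),t))$ with $x(t_0)=x_0$. In the variables
$y=(x-x(t))/r$ and $\tau=(t-t_0)/r^2$, the drift is at most $C(1+|y|)$, and $k$
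is $mr$-Lipschitz in $y$.

For bounded $y_1$, $h>0$ and $\sigma=\tau-\tau_1\ge0$, the function
\[
e^{C_1\sigma}\big(h+h^{-1}(|y-y_1|^2+C_1\sigma)\big)
\]
is a supersolution when $C_1$ is large, and it dominates $|y-y_1|$ at
$\sigma=0$. Comparison, followed by the choice $h=\sqrt\sigma$, gives
$|k(y_1,\tau)-k(y_1,\tau_1)|\le Cmr\sqrt\sigma$. In particular
$|\dot x+\omega'(k_0)|\le C/r$, where $k_0=k(x_0,t_0)$. The same H\"older bound
therefore holds in the straight frame $y=(x-x_0+\omega'(k_0)(t-t_0))/r$.

In that frame let
\[
z=\frac{\Psi-\Psi(x_0,t_0)-k_0\cdot(x-x_0)-\omega(k_0)(t-t_0)}{mr^2}.
\]
Then $z(0,0)=0$, and $\nabla_yz$ is bounded in parabolic H\"older norm on
$\{|y|\le1,\ -\frac12\le\tau\le0\}$. Also
\[
z_\tau=A(k_0+mr\nabla z):\nabla^2z
+m^{-1}\big[\omega(k_0+mr\nabla z)-\omega(k_0)-mr\,\omega'(k_0)\cdot\nabla z\big].
\]
The nonlinearities and their derivatives are uniformly bounded where they are
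evaluated. Repeated interior Schauder estimates give
$|\nabla_y^jz(0,0)|\le C_j$, which is the claim.
\end{proof}

We use this to dispose of the initial layer. For $0<t\le1$, formula
\eqref{chain} and Lemma \ref{reg} show that $U(\Psi;\nabla\Psi)$ has residual
$O(\eps t^{-1/2})$. By Duhamel's formula and Gronwall's lemma, $u$ exists on
$[0,1]$ and stays within $CE_0$ of $U(\Psi;\nabla\Psi)$. This proves Theorem
\ref{main} on $[0,1]$, with $\psi=\Psi$. In Sections
\ref{s:pert}--\ref{s:iter} we move the time origin to $t=1$, so that
\begin{equation}\label{Psibds}
\|\nabla^j\Psi(t)\|\le C_j\ell^{-\nu}(1+t)^{1-j/2}\quad(j\ge2),\qquad
\ell^{-1}\le\min\big(\eps,(1+t)^{-1/2}\big).
\end{equation}

\section{Basic linear estimates}\label{s:basic}

Let $\bar\psi=\theta_0+k\cdot x+\omega(k)t$ with constant $k\in\cK'$. Let $S(t)$
be the solution operator, from time zero, of
$v_t=D\Delta v+f'(U(\bar\psi;k))v$. The decomposition below is that of
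\cite{JNRZ1}; for $d=1$ its $L^\infty$ form is in \cite{dR}. We give a proof
that is valid in every dimension and uniform in $k$.

\begin{proposition}\label{frozen}
We have $\|S(t)g\|\le C\|g\|$ for $t\ge0$. For $t\ge1$,
\[
S(t)g=U_\theta(\bar\psi;k)\,s^p(t)g+\tilde S(t)g,
\]
where $s^p(t)g$ is scalar and
\[
\|\nabla^js^p(t)g\|\le C_jt^{-j/2}\|g\|\quad(j\ge0),\qquad
\|\tilde S(t)g\|\le Ct^{-1/2}\|g\| .
\]
\end{proposition}

\begin{proof}
The bound for $t\le1$ is standard. After a rigid motion, $\theta_0=0$ and
$k=\kappa e_1$ with $\kappa>0$.

\emph{(i) Lifting.} Take an even $\chi\in C_c^\infty(-\frac34,\frac34)$ with
$\sum_m\chi(\cdot-m)=1$, and put $\rho(y)=\int\chi(\zeta)e^{i\zeta y}d\zeta$.
Then $\rho(2\pi l)=\delta_{l0}$ for $l\in\Z$. With $x=(x_1,x')$, define
\[
G(\theta,x)=\sum_{l\in\Z}\rho(\kappa x_1-\theta-2\pi l)\,
g\Big(\frac{\theta+2\pi l}{\kappa},x'\Big).
\]
This function is periodic in $\theta$ and bounded by $C\|g\|$. It satisfies
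$G(k\cdot x,x)=g(x)$, and its spectrum in $x$ lies in
$|\xi_1|\le\frac34\kappa$.

Let $\chi_1(\xi_1)$ be a smooth cutoff equal to one on that set and supported
in $|\xi_1|<\frac78\kappa$. Then $S(t)g$ is obtained by applying to $G$ the
Fourier multiplier $\chi_1e^{tL_{k,\xi}}$ in $x$, and setting
$\theta=\bar\psi$. For Schwartz $g$ this follows from the chain rule. For
bounded $g$ it follows by bounded pointwise approximation, since the kernels
below are integrable.

We regard the symbols $\mathcal M(\xi)$ as operators from $L^2(\T)$ to $C(\T)$.
The $L^1$ norm of the kernel of $\mathcal M$ is at most
\begin{equation}\label{mult}
C\sum_{|\beta|\le d+1}\int\|\partial_\xi^\beta\mathcal M(\xi)\|\,d\xi .
\end{equation}
That $L^1$ norm is unchanged by dilating $\xi$, or by multiplying the symbol by
$e^{ia\cdot\xi}$ with $a\in\R^d$.

\emph{(ii) Damped modes.} Near $\xi=0$ let
$\Pi(\xi)=\varphi(\xi)\langle\tilde\varphi(\xi),\cdot\rangle$ be the analytic
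eigenprojection for $\lambda(\xi)$, with $\varphi(0)=U_\theta$. Let $\alpha$ be
a cutoff with small support, equal to one near zero. For $t\ge1$, the symbol
\[
\chi_1\big[(1-\alpha)e^{tL_{k,\xi}}
+\alpha e^{tL_{k,\xi}}(\mathrm{Id}-\Pi)\big]
\]
and its derivatives of order at most $d+1$ are $O(e^{-ct(1+|\xi|^2)})$.

Indeed, for bounded $\xi$ the operators are sectorial, and the relevant
spectrum lies in $\Re\lambda\le-c$. This uses (D1)--(D2) and the identity
$e^{\mp i\theta}L_{k,\xi}e^{\pm i\theta}=L_{k,\xi\pm k}\mp i\omega$. For large
$\xi$ the bound follows from the energy inequality
\[
\Re\langle L_{k,\xi}v,v\rangle\le-c\|v_\theta\|_{L^2}^2
-(c|\xi|^2-C)\|v\|_{L^2}^2
\]
and its $H^1$ analogue. Both arguments persist in a fixed complex neighborhood,
so Cauchy's estimates bound the derivatives. By \eqref{mult} this part is
$O(e^{-ct})$, and we include it in $\tilde S$.

\emph{(iii) Critical modes.} Let $s^p$ have symbol
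$\alpha e^{t\lambda}\langle\tilde\varphi,\cdot\rangle$. Include in $\tilde S$
the remaining symbol
$\alpha e^{t\lambda}(\varphi(\xi)-\varphi(0))\langle\tilde\varphi,\cdot\rangle$.
Remove the factor $e^{it\omega'\cdot\xi}$ and set $\xi=\zeta/\sqrt t$. By
\eqref{lambda}, the symbol of $\nabla^js^p$ and its $\zeta$-derivatives of
order at most $d+1$ are then $O(t^{-j/2}e^{-c|\zeta|^2})$. The remaining symbol
obeys the same bound with $j=1$. Apply \eqref{mult} and take real parts.
\end{proof}

\section{Linear behavior about modulated waves}\label{s:mod}

Over one time step the preceding decomposition survives slow modulation, with
constants that do not depend on the length of the step.

\begin{proposition}\label{step}
For each $T\ge1$ there is $\delta(T)>0$ with the following property. Suppose
that on $\R^d\times[0,T]$ we have $\nabla\psi\in\cK'$ and
\[
|\nabla^2\psi|+|\nabla\psi_t|+|\psi_t-\omega(\nabla\psi)|
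+|\mathsf B-f'(U(\psi;\nabla\psi))|\le\delta(T).
\]
Then the propagator $\Phi(t,t')$ of $v_t=D\Delta v+\mathsf B(x,t)v$ satisfies
$\|\Phi(t,t')g\|\le C\|g\|$. For each $g$ there is a smooth scalar function
$\phi$ such that
\begin{equation}\label{stepest}
\|\nabla^j\phi\|\le C_jT^{-j/2}\|g\|,\qquad
\big\|\Phi(T,0)g-U_\theta(\psi;\nabla\psi)|_{t=T}\,\phi\big\|
\le CT^{-1/2}\|g\| .
\end{equation}
\end{proposition}

\begin{proof}
Fix $x_0$. Put $k=\nabla\psi(x_0,0)$,
$\bar\psi=\psi(x_0,0)+k\cdot(x-x_0)+\omega(k)t$, and $p(x)=(1+|x-x_0|)^2$.
With $\delta=\delta(T)$,
\[
|\psi-\bar\psi|+|\nabla\psi-k|+|\mathsf B-f'(U(\bar\psi;k))|\le C_T\delta\,p .
\]
Let $S_{x_0}(t,t')$ be the propagator about $U(\bar\psi;k)$. The kernel of
$e^{tD\Delta}$ has Gaussian decay and the potentials are bounded. Hence both
propagators are bounded by $C_T$ on $L^\infty$ and on $p\,L^\infty$. Duhamel's
formula gives
\[
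|\Phi(t,t')g-S_{x_0}(t,t')g|\le C_T\delta\,p\,\|g\| .
\]
Evaluating at $x_0$ and using Proposition \ref{frozen} proves the first
assertion, provided that $C_T\delta\le1$.

Take a partition of unity $\{\chi_l\}$ of bounded overlap, with $\chi_l$
supported within distance $C\sqrt T$ of a point $x_l$ and
$|\nabla^j\chi_l|\le C_jT^{-j/2}$. Set $\phi=\sum_l\chi_l\,s^p_{x_l}(T)g$. The
first bound in \eqref{stepest} follows from Proposition \ref{frozen}. On the
support of $\chi_l$,
\[
|\Phi(T,0)g-U_\theta(\psi;\nabla\psi)\,s^p_{x_l}(T)g|
\le(CT^{-1/2}+C_T\delta)\|g\| .
\]
Choose $C_T\delta\le T^{-1/2}$, multiply by $\chi_l$, and sum.
\end{proof}

\section{Nonlinear perturbation equations}\label{s:pert}

Write $K=\nabla\Psi$, $\psi=\Psi+w$ and $k=\nabla\psi$. Between updates, the
phase correction $w$ will solve the semilinear equation
\begin{equation}\label{weq}
w_t=a:\nabla^2w+b\cdot\nabla w+q[\nabla w,\nabla w],
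\end{equation}
where
\[
a=A(K),\qquad b=\omega'(K)+A'(K):\nabla^2\Psi,\qquad q=\tfrac12\omega''(K).
\]
Then
\begin{equation}\label{psieq}
\psi_t=\omega(k)+\Gamma+\gamma,\qquad \Gamma:=A(k):\nabla^2\psi,
\end{equation}
where
\begin{align*}
-\gamma={}&\omega(K+\nabla w)-\omega(K)-\omega'(K)\cdot\nabla w
-q[\nabla w,\nabla w]\\
&+\big(A(K+\nabla w)-A(K)-A'(K)\nabla w\big):\nabla^2\Psi
+\big(A(K+\nabla w)-A(K)\big):\nabla^2w .
\end{align*}

Let $V_1=\sum V_{ij}(\theta;k)\partial_i\partial_j\psi$. With $x$-derivatives
taken at fixed $\theta$, define
\begin{equation}\label{R2}
\begin{aligned}
R_2={}&U_k\cdot\nabla\Gamma+\Gamma\,\partial_\theta V_1+[\partial_tV_1]_\omega
-\tfrac12f''(U)[V_1,V_1]\\
&-D\big(\Delta U+2k\cdot\nabla\partial_\theta V_1
+\Delta\psi\,\partial_\theta V_1\big).
\end{aligned}
\end{equation}
Here $U=U(\theta;k)$, and $[\partial_tV_1]_\omega$ means $\partial_tV_1$
computed with $\omega(k)$ in place of $\psi_t$. Thus
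$R_2=R_2(\theta;k,\nabla^2\psi,\nabla^3\psi)$ is the sum of a term linear in
$\nabla^3\psi$ and a term quadratic in $\nabla^2\psi$.

If $\nu=2$, put $Z=0$. If $\nu=1$, then (S) holds, so
$[\partial_tV_1]_\omega=0$. Every other term in \eqref{R2} is even in $\theta$,
because $U$ is even and $V_1$ is odd. We may then let $Z(\theta,x,t)$ be the
even solution of
\[
L_KZ=R_2(\cdot\,;K,\nabla^2\Psi,\nabla^3\Psi).
\]
In both cases our approximate solution is
\[
u_a[w]=\big(U(\theta;k)+V_1+Z\big)\big|_{\theta=\psi} .
\]

\begin{lemma}\label{residual}
Let $T\ge1$ and let $w$ solve \eqref{weq} near time $t$. Suppose that either
$w=0$, or $t\ge T$ and
\begin{equation}\label{wbds}
\|\nabla w\|\le Bt^{-1/2},\qquad \|\nabla^2w\|\le Bt^{-1},\qquad
\|\nabla^3w\|+\|\nabla^4w\|\le BT^{-1/4}t^{-5/4},
\end{equation}
where $B$ is at most a small constant independent of $T$. Then the residual of
$u_a[w]$ satisfies
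\[
\|\cR(t)\|\le C\big(\eps^{1/2}+BT^{-1/4}\big)(1+t)^{-5/4}.
\]
\end{lemma}

\begin{proof}
Insert $\cU=U+V_1+Z$ in \eqref{chain}. Eliminate time derivatives by
\eqref{whit} and \eqref{psieq}, and expand $f$. Assign order $j-1$ to
$\nabla^j\psi$, $\nabla^j\Psi$ and $\nabla^jw$ for $j\ge2$.

The terms of order zero cancel by the profile equation. Those of order one are
\[
\sum\partial_i\partial_j\psi\,(A_{ij}U_\theta+F_{ij}-L_kV_{ij}),
\]
which vanishes by \eqref{cell}. Those of order two are $R_2-L_kZ$. What is left
is bounded by $C\sum_{j\le2}|\nabla^j\gamma|$, plus monomials of order at least
three in $|\nabla^j\Psi|$ for $2\le j\le5$ and $|\nabla^jw|$ for $2\le j\le4$.

By \eqref{Psibds}, such a monomial without a factor of $w$ is at most
\begin{equation}\label{pure}
C\ell^{-1}(1+t)^{-1}\le C\eps^{1/2}(1+t)^{-5/4}.
\end{equation}
Any other monomial contains $\nabla^3w$ or $\nabla^4w$, or else contains
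$\nabla^2w$ times a factor that is $O(t^{-1/2})$. Since
$t^{-3/2}\le T^{-1/4}t^{-5/4}$ for $t\ge T$, it is $O(BT^{-1/4}t^{-5/4})$.
Taylor's formula gives $\sum_{j\le2}|\nabla^j\gamma|\le CB^2t^{-3/2}$, which
obeys the same bound.

Finally, $R_2-L_kZ$ differs from its value at $w=0$ by at most
\[
C\big(|\nabla^3w|+|\nabla^2w|(|\nabla^2\Psi|+|\nabla^2w|)
+|\nabla w|(|\nabla^3\Psi|+|\nabla^2\Psi|^2)\big)
\le CBT^{-1/4}t^{-5/4}.
\]
For $\nu=1$ its value at $w=0$ is zero. For $\nu=2$ that value is
$O(|\nabla^3\Psi|+|\nabla^2\Psi|^2)=O(\ell^{-2}(1+t)^{-1/2})$, which is bounded
by \eqref{pure}.
\end{proof}

The error $v=u-u_a[w]$ satisfies
\begin{equation}\label{veq}
v_t=D\Delta v+f'(u_a)v+\mathcal N-\cR,\qquad
|\mathcal N|\le C|v|^2\quad\text{for }|v|\le1 .
\end{equation}

\section{Phase estimate}\label{s:phase}

\begin{proposition}\label{phase}
Let $T\ge1$. Let $\phi_m$, $m\ge1$, be smooth functions with all derivatives
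bounded, such that
\[
\|\nabla^j\phi_m\|\le\eta\,T^{-j/2}m^{-5/4},\qquad 0\le j\le4 .
\]
Let $w$ vanish for $t<T$, jump by $\phi_m$ at $t=mT$, and solve \eqref{weq}
between jumps. If $\eta$ is at most a small constant independent of $T$, then
$w$ is global, $\|w\|\le C\eta$, and \eqref{wbds} holds with $B=C\eta$.
\end{proposition}

\begin{proof}
By \eqref{Psibds}, and because $\omega\equiv0$ when $\nu=1$, we have for
$t\ge T$
\begin{equation}\label{coef}
a\ge\vartheta,\qquad
|\nabla^ja|+|\nabla^jq|\le C_jt^{-j/2}\ \ (j\ge0),\qquad
|\nabla^jb|\le C_jt^{-(j+1)/2}\ \ (j\ge1).
\end{equation}
These bounds are invariant under parabolic scaling. The size of $b$ itself will
not enter any estimate. We may therefore take $T=1$. It suffices to prove
\[
\|\nabla^jw(t)\|\le C\eta\,t^{-p_j},\qquad p_j=\min(j/2,\,5/4),\qquad
0\le j\le4 .
\]

\emph{(i) Linear smoothing.} Let $P(t,t')$ be the propagator of
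$\partial_t-\mathcal L$, where $\mathcal L=a:\nabla^2+b\cdot\nabla$. For
$\max(1,t/2)\le t'<t$ and $0\le i\le j\le4$, we claim that
\begin{equation}\label{bern}
\|\nabla^jP(t,t')\phi\|\le C(t-t')^{-(j-i)/2}
\sum_{l\le i}t^{-(i-l)/2}\|\nabla^l\phi\| .
\end{equation}
We use Bernstein's method. Rescale so that $t=1$. A solution $z$ satisfies
\[
(\partial_t-\mathcal L)|\nabla^lz|^2\le-\vartheta|\nabla^{l+1}z|^2
+C\sum_{l'\le l}|\nabla^{l'}z|^2,
\]
where $C$ involves only the bounds \eqref{coef}. Let $\sigma$ be the time
elapsed since $t'$, and put
$Y=\sum_{l\le j}c^{\,l}\sigma^{(l-i)_+}|\nabla^lz|^2$. For small $c>0$, the
derivative of the $l$th weight is absorbed by the dissipation in the preceding
term. Hence $(\partial_t-\mathcal L)Y\le CY$, and the maximum principle gives
\eqref{bern}.

\emph{(ii) The supremum.} The quadratic term in \eqref{weq} may be read as a
drift. So $\|w\|$ does not increase between jumps, and
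$\|w\|\le\sum\|\phi_m\|\le C\eta$ as long as $w$ exists.

\emph{(iii) Derivatives.} Put
\[
\zeta(t)=\sup_{1\le s\le t}\ \max_{1\le j\le4}s^{p_j}\|\nabla^jw(s)\|,
\qquad Q=q[\nabla w,\nabla w].
\]
For $t\ge2$,
\[
w(t)=P(t,t/2)w(t/2)+\sum_{t/2<m\le t}P(t,m)\phi_m
+\int_{t/2}^tP(t,s)Q(s)\,ds .
\]
For $1\le t<2$ the first term is absent and the integral starts at $1$. Fix
$1\le j\le4$ and apply $\nabla^j$ to each term.

By (ii) and \eqref{bern} with $i=0$, the first term contributes at most
$C\eta t^{-j/2}$. For the sum, use $i=0$ when $t-m\ge1$ and $i=j$ otherwise.
It contributes at most
\[
C\eta\,t^{-5/4}\sum_{t/2<m\le t}(1+t-m)^{-j/2}\le C\eta\,t^{-p_j}.
\]
For the integral, Leibniz' rule gives
$\|\nabla^lQ(s)\|\le C\zeta(t)^2s^{-1/2-p_{l+1}}$ for $0\le l\le3$. Use
\eqref{bern} with $i=j-1$, and the inequality $p_j\le p_{l+1}+(j-1-l)/2$. The
integral contributes at most
\[
C\zeta(t)^2\,t^{-1/2-p_j}\int_{t/2}^t(t-s)^{-1/2}ds\le C\zeta(t)^2t^{-p_j}.
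\]

Thus $\zeta\le C\eta+C\zeta^2$. The function $\zeta$ is continuous between
integers, and at an integer it jumps by at most $\eta$. For small $\eta$,
continuous induction gives $\zeta\le2C\eta$. Equation \eqref{weq} is
semilinear, so this bound also gives global existence.
\end{proof}

\section{Nonlinear iteration scheme}\label{s:iter}

\begin{proof}[Proof of Theorem \ref{main}]
Let $E=C_*E_0$. We shall choose, in this order, $T$ large, $C_*\ge1$ large and
$\delta_0$ small. Until those choices are made, constants $C$ are independent
of all three.

We construct the jumps $\phi_m$ inductively. The function $w$ is taken right
continuous, and $v_n=u(nT)-u_a[w](nT)$. The induction hypothesis is that $u$
exists on $[0,nT]$, that $\phi_1,\dots,\phi_n$ have been chosen with
\begin{equation}\label{jumps}
\|\nabla^j\phi_m\|\le C_0E\,T^{-j/2}m^{-5/4}\qquad(0\le j\le4),
\end{equation}
and that
\begin{equation}\label{ind}
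\|v_m\|\le E(m+1)^{-5/4}\qquad(0\le m\le n).
\end{equation}
Here $C_0$ is the largest of the constants $C_j$, $j\le4$, in
\eqref{stepest}. For $n=0$ we have $w=0$. The initial layer estimate and the
bound $|V_1|+|Z|\le C\eps$ give $\|v_0\|\le CE_0$, so \eqref{ind} holds when
$C_*$ is large.

\emph{(i) One time step.} Proposition \ref{phase}, with all later jumps set to
zero, provides $w$ on $I_n=[nT,(n+1)T]$. It satisfies \eqref{wbds} with $B=CE$.
In particular $\nabla\psi\in\cK'$ when $E$ is small. Integrating the bound of
Lemma \ref{residual} gives
\begin{equation}\label{intres}
\int_{I_n}\|\cR\|\,dt\le C\big(\eps^{1/2}+T^{-1/2}E\big)(n+1)^{-5/4}.
\end{equation}
For $n=0$ we have used $w=0$ here.

By \eqref{Psibds}, \eqref{psieq} and \eqref{wbds}, the quantities in the
hypothesis of Proposition \ref{step}, with $\mathsf B=f'(u_a)$, are $O(E)$. So
that proposition applies on $I_n$ once $\delta_0$ is small. Apply Duhamel's
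formula to \eqref{veq}. If $TE$ is small, a continuity argument shows that $u$
exists on $I_n$, with
\begin{equation}\label{between}
\sup_{t\in I_n}\|v(t)\|\le CE(n+1)^{-5/4}.
\end{equation}

Let $\phi_{n+1}$ be the function given by Proposition \ref{step} for $g=v_n$.
It satisfies \eqref{jumps}. Just before time $(n+1)T$, estimates
\eqref{stepest}, \eqref{intres} and \eqref{between} give
\begin{equation}\label{before}
\|v-U_\theta(\psi;\nabla\psi)\,\phi_{n+1}\|
\le C\big(T^{-1/2}E+\eps^{1/2}+TE^2\big)(n+1)^{-5/4}.
\end{equation}

\emph{(ii) Updating the phase.} Write $\phi=\phi_{n+1}$. The correctors and
their $\theta$-derivatives are $O(E)$, so Taylor's formula gives
\begin{align*}
\|u_a[w+\phi]-u_a[w]-U_\theta(\psi;\nabla\psi)\,\phi\|
&\le C\big(\|\nabla\phi\|+\|\nabla^2\phi\|+\|\phi\|^2+E\|\phi\|\big)\\
&\le C\big(T^{-1/2}E+E^2\big)(n+1)^{-5/4}.
\end{align*}
Combining this with \eqref{before}, and using
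$(n+1)^{-5/4}\le3(n+2)^{-5/4}$, we obtain
\[
\|v_{n+1}\|\le C\big(T^{-1/2}+C_*^{-1}+TE\big)\,E\,(n+2)^{-5/4}.
\]
Choose $T$ so that $CT^{-1/2}\le\frac13$, then $C_*\ge3C$. Finally choose
$\delta_0$ so that $CTE\le\frac13$ and the smallness conditions used above
hold. This proves \eqref{ind} for $n+1$ and closes the induction.

\emph{(iii) Conclusion.} Now $T$ and $C_*$ are fixed. Proposition \ref{phase}
gives the first line of \eqref{decay}. By \eqref{between}, \eqref{Psibds} and
\eqref{wbds},
\[
\|u-U(\psi;\nabla\psi)\|\le\|v\|+C\|\nabla^2\psi\|+\|Z\|
\le CE_0(1+t)^{-1}+C\ell^{-\nu},
\]
which is the second line. Together they imply \eqref{uniform}.
\end{proof}

\section{Nonlinear stability}\label{s:stab}

It remains to verify \eqref{W}. Keeping $A$ and $\omega$ unchanged near the
compact set under consideration, we extend them to smooth functions on $\R^d$
that are constant outside a compact set, with $A$ uniformly positive definite.
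Under (S) we keep $\omega\equiv0$.

We use the interior gradient estimate of Ladyzhenskaya and Ural'tseva; see
\cite[Ch.~VI]{LSU} or \cite[Ch.~XII]{Li}. It states that if a smooth solution
of \eqref{whit} has $|\nabla\Psi|\le\Lambda$ in a unit parabolic cylinder, then
$\nabla\Psi$ is H\"older continuous in the half cylinder. The exponent and norm
depend only on $d$, $\Lambda$, $A$ and $\omega$. Schauder estimates then bound
all higher derivatives.

Suppose that $\omega\equiv0$ and that $\Psi_0$ is $\Lambda$-Lipschitz. Then
\eqref{whit} has a solution with
\begin{equation}\label{class}
\|\nabla\Psi\|\le\Lambda,\qquad\|\Psi(t)-\Psi_0\|\le C\sqrt t,\qquad
\|\nabla^j\Psi(t)\|\le C_jt^{(1-j)/2}\quad(j\ge2).
\end{equation}
Indeed, for smooth periodic data the first two bounds follow by comparison, and
the third is the interior estimate at scale $\sqrt t$. General data are treated
by locally uniform approximation.

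The solution is unique in this class. For $t\ge t_0>0$, the difference of two
solutions satisfies a linear equation with bounded coefficients and no term of
order zero. It is therefore at most $C\sqrt{t_0}$, and we let $t_0\to0$.

\begin{lemma}\label{C2}
If moreover $\|\nabla^2\Psi_0\|\le\eps$, then
$\|\nabla^2\Psi(t)\|\le C\ell(t)^{-1}$. The gradient $\nabla\Psi$ is continuous
up to $t=0$ and stays in the closed convex hull of the range of $\nabla\Psi_0$.
\end{lemma}

\begin{proof}
Let $z$ be $\Psi$ minus the tangent plane of $\Psi_0$ at $x_0$. It solves the
linear equation $z_t=A(\nabla\Psi):\nabla^2z$. Quadratic barriers give
$|z|\le C\eps(|x-x_0|^2+t)$. By \eqref{class}, the coefficients have uniform
H\"older bounds at scale $\sqrt t$. Schauder estimates then give
\[
|\nabla z(x_0,t)|\le C\eps\sqrt t,\qquad|\nabla^2\Psi(x_0,t)|\le C\eps .
\]
With \eqref{class}, this proves the bound on $\nabla^2\Psi$ and the continuity
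of $\nabla\Psi$. Each directional derivative $\partial_e\Psi$ is now a bounded
solution of a linear equation with bounded coefficients and no term of order
zero. Its supremum therefore does not increase, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{balloon}]
Lemma \ref{C2} gives \eqref{W}. The rescalings
$\lambda^{-1}\Psi(\lambda x,\lambda^2t)$ satisfy \eqref{class} uniformly in
$\lambda$. By compactness and uniqueness they converge to the solution issued
from the limit datum, locally smoothly for $t>0$. That solution is self-similar,
since its datum is homogeneous of degree one. Take $\lambda=\sqrt t$ and use
\eqref{decay}.
\end{proof}

For Theorem \ref{orbital} the range of $\nabla\Psi_0$ may surround the origin,
so the convex hull gives no information. We use instead that entire classical
solutions of the eikonal equation are affine, in a form that is stable under
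limits. Compare \cite{CC}, and John's theorem on rotation and strain \cite{J}.

\begin{lemma}\label{rigid}
Let $\omega\equiv0$. For every $\rho>0$ there is $\delta>0$ such that, if
$\Psi_0\in C^2(\R^d)$ and $\big||\nabla\Psi_0|-k_*\big|\le\delta$ everywhere,
then $\big||\nabla\Psi|-k_*\big|\le\rho$ everywhere for $t>0$.
\end{lemma}

\begin{proof}
Otherwise there are solutions $\Psi^n$, corresponding to $\delta=1/n$, that
violate the conclusion. After translating, rescaling and subtracting a
constant, the violation occurs at $(0,1)$ and $\Psi_0^n(0)=0$. By
\eqref{class}, a subsequence converges to a solution $\Psi$, locally uniformly
for $t\ge0$ and locally smoothly for $t>0$. Its datum $\Psi_0$ is
$k_*$-Lipschitz.

Fix $R>0$. The gradient of $\Psi_0^n$ vanishes nowhere, so we can follow its
gradient line through the origin for length $R$ in both directions. In the limit
we obtain points $x_\pm$ with $|x_\pm|\le R$ and $\pm\Psi_0(x_\pm)\ge k_*R$.
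The Lipschitz bound forces $|x_+-x_-|\ge2R$, so $x_\pm=\pm Re_R$ for a unit
vector $e_R$. It also gives
\[
k_*\big(R-|x-Re_R|\big)\le\Psi_0(x)\le k_*\big(|x+Re_R|-R\big).
\]
Let $R\to\infty$ along a sequence with $e_R\to e$. Then $\Psi_0=k_*e\cdot x$.
By uniqueness $\Psi\equiv\Psi_0$, so $|\nabla\Psi(0,1)|=k_*$. This is a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orbital}]
\emph{(i) A global phase.} Let $\mathcal P=\{|k|=k_*\}\times\T$, and write
$U(\theta)$ for the common profile. For $r>0$ consider the map
\[
\iota_r:\mathcal P\to L^2(|y|<r),\qquad(k,\theta)\mapsto U(k\cdot y+\theta).
\]
Since $U$ is a nonconstant solution of a second-order differential equation,
$U_\theta$ vanishes on no interval. Hence $\iota_r$ is an immersion.

If $(k,\theta)$ and $(k',\theta')$ have the same image, comparison of gradients
gives $k'=\pm k$. The two patterns then agree everywhere, by uniqueness for the
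profile equation. So the fibers of $\iota_r$ are the orbits of the finite group
$\mathcal G$ of maps $(k,\theta)\mapsto(\pm k,\pm\theta+\theta_0)$ for which
$U(\pm\,\cdot+\theta_0)=U$. This group acts freely, and $\iota_r$ embeds
$\mathcal P/\mathcal G$.

For small $\delta$, project $u_0(x+\cdot)$ to the nearest point of the image of
$\iota_1$. This defines a continuous map from $\R^d$ to $\mathcal P/\mathcal G$.
As $\R^d$ is simply connected, it lifts to a continuous map
$(k(x),\theta(x))\in\{|k|=k_*\}\times\R$, and
\[
|u_0(x+y)-U(k(x)\cdot y+\theta(x))|\le C\delta\qquad(|y|\le1).
\]

For $|y|\le\frac12$, compare the patterns attached to $x$ and to $x+y$ on the
ball of radius $\frac12$ about $x$. Since $\iota_{1/2}$ embeds the quotient,
their parameters agree to within $C\delta$, up to a deck transformation. That
transformation is the identity at $y=0$, hence for all $|y|\le\frac12$ by
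continuity. Therefore
\[
|\theta(x+y)-\theta(x)-k(x)\cdot y|\le C\delta .
\]
Let $\Psi_0$ be the convolution of $\theta$ with an even mollifier supported in
$|y|\le\frac12$. Then
\[
\big\||\nabla\Psi_0|-k_*\big\|+\|\nabla^2\Psi_0\|
+\|u_0-U(\Psi_0;\nabla\Psi_0)\|\le C\delta .
\]

\emph{(ii) Evolution.} Fix a closed annulus $\cK\subset\cB$ around the sphere
$|k|=k_*$, and let $\rho'>0$ be smaller than the distance from that sphere to
$\partial\cK$. For small $\delta$, Lemmas \ref{C2} and \ref{rigid} give
$\big||\nabla\Psi|-k_*\big|\le\rho'$. They also give \eqref{W} with $\nu=1$,
$\eps=C\delta$, and $M$ independent of $\delta$ and $\rho'$. By
\eqref{uniform} and Taylor's formula on unit balls,
\[
\dist_*(u(t))\le C(\rho'+\delta^{1/2})\qquad(t\ge0).
\]
Choose $\rho'$ small, and then $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rare}]
Replacing $\Psi$ by $-\Psi$ in \eqref{whit} if necessary, we may assume that
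$\omega''\le-c_0<0$ on $\cK$, with $c_0\le1$, and that $\nabla^2\Psi_0\ge0$.
Local existence, the maximum principle for $\partial_e\Psi$ and the interior
estimate give a global smooth solution with $\nabla\Psi\in\cK$. Its derivatives
of positive order are bounded on bounded time intervals.

Differentiating \eqref{whit} twice shows that the Hessian $Y=\nabla^2\Psi$
satisfies
\[
Y_t=a:\nabla^2Y+b\cdot\nabla Y+Y\omega''Y+NY+YN^{\mathsf T},\qquad
|N|\le C(|\nabla^3\Psi|+|Y|^2),
\]
with $a,b$ as in \eqref{weq}. If $Ye=\lambda e$ and $|e|=1$, the $(e,e)$
component of the last three terms is
$\lambda^2\omega''[e,e]+2\lambda\,e\cdot Ne$. The maximum principle for the
smallest eigenvalue therefore gives $Y\ge0$; compare \cite{GGIS}.

Let $\Lambda(t)$ be the supremum in $x$ of the largest eigenvalue. The maximum
principle gives the Oleinik-type inequality
$\Lambda'\le-c_0\Lambda^2+2\|N\|\Lambda$, and so
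\[
\Lambda(t)\le\frac{\exp\big(2\int_0^t\|N\|\,ds\big)}{\eps^{-2}+c_0t}.
\]
As long as $\Lambda\le4c_0^{-1}\ell^{-2}$, Lemma \ref{reg} gives
\[
\int_0^t\|N\|\,ds\le C\int_0^\infty\big(\ell^{-2}s^{-1/2}+\ell^{-4}\big)ds
\le C\eps .
\]
For small $\eps$ this yields $\Lambda\le2c_0^{-1}\ell^{-2}$. Continuous
induction proves \eqref{W} with $\nu=2$.

For the first-order equation, the characteristic map is
$y\mapsto y-t\,\omega'(\nabla\Psi_0(y))$. It is proper, and its Jacobian
$\mathrm{Id}-t\omega''\nabla^2\Psi_0$ has eigenvalues at least one. It is
therefore a diffeomorphism, and $\Psi^0$ is a global classical solution. Along
characteristics its Hessian solves $\dot Y=Y\omega''Y$, so
$\|\nabla^2\Psi^0\|\le C\ell^{-2}$.

The difference $\Psi-\Psi^0$ solves a transport equation with Lipschitz
velocity, zero data, and source $A(\nabla\Psi):\nabla^2\Psi=O(\ell^{-2})$.
Hence $\|\Psi-\Psi^0\|\le C\log(1+\eps^2t)$. The inequality
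$\|\nabla g\|^2\le C\|g\|\,\|\nabla^2g\|$, combined with \eqref{decay}, now
gives \eqref{inviscid}.
\end{proof}

\end{document}
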